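\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Prioritized Johnson--Lindenstrauss embeddings with small distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every sequence of points in a Hilbert space can be embedded with distortion $1+\eps$ so that the $j$-th point uses only the first $e^{O(1/\sqrt{\eps})}\log(j+1)$ coordinates, however many points follow it. We prove this statement and show that the bound is optimal up to the constant in the exponent. This answers a question of Elkin, Filtser, and Neiman on prioritized dimension reduction. The embedding is built by steering selected points to their images under random projections, which are renewed at a sequence of switching times, while all other points follow. That they can follow is the content of our second result: a map of distortion $1+\eta$ from a subset of $\R^d$ to $\R^k$ extends to a map from $\R^d$ to $\R^{d+k}$ of distortion $1+O(1/\log^2(1/\eta))$, with an absolute constant. This rate, which is also optimal, was established on the real line by Mahabadi, Makarychev, Makarychev, and Razenshteyn, who left higher dimensions open.
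\end{abstract}

\maketitle

\section*{Introduction}

The points of a large data set are seldom of equal importance. A few are transmitted and compared all the time, most only rarely, and a compressed representation should charge each point according to its rank rather than the size of the whole set. For Euclidean data this wish takes the form of a

\medskip
\noindent{\bf Meta-theorem.} \emph{All mutual distances in a point cloud can be nearly preserved while each point receives a number of coordinates that is logarithmic in the number of points more important than it.}
\medskip

If no point is preferred to another, this is the lemma of Johnson and Lindenstrauss \cite{JL84}: $n$ points embed with distortion $1+\eps$ in dimension $O(\eps^{-2}\log n)$, a bound which is optimal in general \cite{LN17}. Elkin, Filtser, and Neiman \cite{EFN18} introduced \emph{prioritized} embeddings, in which the points are ranked as $x_1,x_2,\dots$ and the image of $x_j$ has to vanish outside the first $k(j)$ coordinates. They asked for a prioritized form of the Johnson--Lindenstrauss Lemma. The strongest answer known to us is due to Mahabadi, Makarychev, Makarychev, and Razenshteyn.

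\begin{Theorem}[\cite{MMMR18}]
Fix $\delta>0$. Every finite ranked subset of $\R^d$ has a Euclidean embedding in which $x_j$ uses only the first $O(\log^{3+\delta}j)$ coordinates, and whose restriction to $x_1,\dots,x_j$ has distortion $O(\log\log j)$.
\end{Theorem}

The distortion here is unbounded, for the following reason. Once the first points have been projected, the later ones, which may fill their linear span, must be placed consistently with them, and a linear map cannot do this. The remedy of \cite{MMMR18} is an \emph{outer extension}: a map of distortion $D$ from a subset of $\R^d$ to $\R^k$ extends to a map from $\R^d$ to $\R^{d+k}$ of distortion $3D$. The factor $3$ is lost at each use, even if $D=1+\eta$ is close to $1$. For such near-isometries the same paper obtains distortion $1+O(\sqrt\eta)$ when a single point is added, and $1+\Theta(1/\log^2(1/\eta))$ when $d=k=1$, and it leaves the general case open. Terminal embeddings \cite{NN19} do not help directly, because they do not control distances between two of the later points. Prioritized labelings and embeddings into $\ell_\infty$ are studied in \cite{EN20,FGK20}.

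We treat the question as a steering problem, in a way that resembles the scheme by which Bongini, Fornasier, Junge, and Scharf \cite{BFJS15} control a high-dimensional alignment model through a random projection. They require the Johnson--Lindenstrauss property along whole trajectories. They act on selected agents only and let the others follow. Finally, since the trajectories react to the matrix, they propose to draw a new matrix at each switching time, after the points on which it must be accurate have been determined \cite[Remarks 5.2 and 5.3]{BFJS15}. We also renew our matrices, and the first two features have loose analogues here. A selected point $a$ travels to its projection $Ma$ along
\[
t\longmapsto(\cos t\cdot a,\ \sin t\cdot Ma),\qquad 0\le t\le \pi/2 .
\]
The key observation is that, if $M$ has distortion $1+\eta$, a form of the Johnson--Lindenstrauss property persists along these trajectories for \emph{complex} times up to $|t|=\frac12\log(1/\eta)$. This yields a feedback law on a large circle of times, which assigns a trajectory to every other point of the space. Harnack's inequality then shows that mutual distances barely change during the comparatively short real time $\pi/2$. The argument applies to any near-isometry in place of $M$ and gives our first result.

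\begin{Theorem}\label{in:ext}
Let $A\subset\R^d$ and let $f:A\to\R^k$ have distortion at most $1+\eta$, where $0<\eta<e^{-\pi}$. Then there is a map $F:\R^d\to\R^d\oplus\R^k$ with $F(a)=(0,f(a))$ for $a\in A$ and with distortion at most
\[
\frac{\log^2(1/\eta)+\pi^2}{\log^2(1/\eta)-\pi^2}.
\]
\end{Theorem}

We then apply this theorem to many blocks of coordinates at once, and repeat with new matrices. The losses of the rounds form a geometric series, and we arrive at the main result.

\begin{Theorem}\label{in:main}
Let $0<\eps\le1$.
\begin{itemize}
\item[(a)] Every finite or infinite sequence $x_1,x_2,\dots$ in a real Hilbert space has an embedding into $\ell_2$ of distortion at most $1+\eps$ in which $x_j$ uses only the first $e^{100/\sqrt\eps}\log_2(j+1)$ coordinates.
\item[(b)] For every $j\ge 2^{10}e^{1/(9\sqrt\eps)}$ there is a finite ranked set such that, under any embedding into $\ell_2$ of distortion at most $1+\eps$, its first $j$ points span at least $\frac1{16}e^{1/(20\sqrt\eps)}\log j$ dimensions.
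\end{itemize}
\end{Theorem}

Thus priorities cost nothing in the dependence on $j$, while the dependence on the accuracy necessarily changes from $\eps^{-2}$ to $e^{\Theta(1/\sqrt\eps)}$.

Several ingredients have a history. The real trajectory above is the leapfrog motion from work on the Kneser--Poulsen conjecture \cite{BC02}. Extending a holomorphic family of trajectories through a boundary value problem is modeled on the theory of holomorphic motions in the plane \cite{Slo91}, and solving such a problem by iterating the conjugation operator is classical, see \cite{Weg92}. Harnack's inequality was applied to holomorphic motions by Astala \cite{Ast94}, and with a gain from symmetry by Smirnov \cite{Smi10}. The dyadic recursion in the proof of (b) is akin to Kalton's estimate for near-isometries of balls \cite{Kal03}. Earlier extension theorems for near-isometries, such as \cite{TV84}, concern special sets and have constants depending on the dimension.

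Section \ref{sec:model} fixes the setting and quotes the two results on which we rely. Section \ref{sec:traj} studies the trajectories in complex time and constructs the feedback law. Section \ref{sec:one} proves Theorem \ref{in:ext} and so reduces the dimension of one selected group of points. Section \ref{sec:prior} handles a full ranking and proves Theorem \ref{in:main}(a), and Section \ref{sec:lower} proves part (b). Two elementary lemmas of Fourier analysis are deferred to the Appendix.

\section{The prioritized embedding problem}\label{sec:model}

All norms are Euclidean and $\log$ is the natural logarithm. For a real number $k\ge1$ we identify $\R^k$ with the space of sequences in $\ell_2$ that vanish after the coordinate $\lfloor k\rfloor$. The \emph{distortion} of an injective map is the product of its Lipschitz constant and that of its inverse.

\begin{Definition}
Let $\Theta\ge1$. A map $F$ between subsets of Hilbert spaces is a \emph{$\Theta$-embedding} if, for all $x,x'$ in its domain,
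\[
\Theta^{-1}\|x-x'\|^2\le\|F(x)-F(x')\|^2\le\Theta\|x-x'\|^2 .
\]
\end{Definition}

A map has distortion at most $\Theta$ exactly when some positive multiple of it is a $\Theta$-embedding. Under composition the parameters $\Theta$ multiply. On the other hand, if $F_1,\dots,F_s$ are $\Theta$-embeddings, then so is $(x_1,\dots,x_s)\mapsto(F_1(x_1),\dots,F_s(x_s))$, whatever the value of $s$.

\begin{Definition}
Put $\lambda_j:=\log_2(j+1)\ge1$. A sequence $x_1,x_2,\dots$ in $\ell_2$ has \emph{overhead} $P\ge1$ if $x_j\in\R^{P\lambda_j}$ for every $j$.
\end{Definition}

Our task is to reach a constant overhead by a $(1+\eps)$-embedding. We use two classical results.

\begin{Lemma}[\cite{JL84}, in the form of \cite{DG03}]\label{le:JL}
Let $0<\eta\le1/2$ and $N\ge2$, and let $k\ge12\eta^{-2}\log N$ be an integer. For every set $A\subset\R^d$ of at most $N$ points there is a matrix $M\in\R^{k\times d}$ such that
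\[
(1-\eta)\|a-a'\|^2\le\|Ma-Ma'\|^2\le(1+\eta)\|a-a'\|^2\qquad\text{for all }a,a'\in A .
\]
\end{Lemma}

For $k<d$ the matrix is a rescaled random projection, drawn once $A$ is fixed.

\begin{Lemma}[Kirszbraun \cite{Kir34}]\label{le:K}
A Lipschitz map from a subset of a Euclidean space to a Euclidean space extends to the whole space with the same Lipschitz constant.
\end{Lemma}

\section{A Johnson--Lindenstrauss property in complex time}\label{sec:traj}

In this section and the next we fix $0<\eta<e^{-\pi}$, a nonempty set $A\subset\R^d$, and a map $f:A\to\R^k$ with
\begin{equation}\label{eq:near}
(1-\eta)\|a-a'\|^2\le\|f(a)-f(a')\|^2\le(1+\eta)\|a-a'\|^2\qquad\text{for all }a,a'\in A .
\end{equation}
Let $E:=\R^d\oplus\R^k$. For $\zeta\in\C^{d+k}$ we write $\re\zeta,\im\zeta\in E$ for the real and imaginary parts, and $\zeta\cdot\zeta:=\sum_l\zeta_l^2$, without complex conjugation. Then
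\begin{equation}\label{eq:bil}
\re(\zeta\cdot\zeta)=\|\re\zeta\|^2-\|\im\zeta\|^2 .
\end{equation}
With $\omega:=\frac12\log(1/\eta)$, the trajectory of $a\in A$ is the entire function
\begin{equation}\label{eq:traj}
\gamma_a(z):=\big(\cos(\omega z)\,a,\ \sin(\omega z)\,f(a)\big),\qquad z\in\C .
\end{equation}
It starts at $\gamma_a(0)=(a,0)$ and arrives at $\gamma_a(\tau)=(0,f(a))$ at the time
\begin{equation}\label{eq:tau}
\tau:=\frac{\pi}{2\omega}=\frac{\pi}{\log(1/\eta)}<1 .
\end{equation}

\begin{Lemma}\label{le:cone}
Let $\kappa:=\sqrt{1-\eta/2}$. For all $a,a'\in A$ and $|z|\le1$,
\[
\|\im(\gamma_a(z)-\gamma_{a'}(z))\|\le\kappa\,\|\re(\gamma_a(z)-\gamma_{a'}(z))\| .
\]
\end{Lemma}

\begin{proof}
Put $\zeta:=\gamma_a(z)-\gamma_{a'}(z)$, $r:=\|a-a'\|$, and $\rho:=\|f(a)-f(a')\|$. The Taylor series give
\[
|\sin(\omega z)|^2\le\sinh^2\omega\le\frac1{4\eta},\qquad|\cos(\omega z)|^2\le\cosh^2\omega\le\frac1\eta .
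\]
Since $\zeta\cdot\zeta=r^2+\sin^2(\omega z)(\rho^2-r^2)$ and $|\rho^2-r^2|\le\eta r^2$, we have $\re(\zeta\cdot\zeta)\ge\frac34r^2$. Moreover
\[
\|\re\zeta\|^2\le\frac{r^2}{\eta}+\frac{\rho^2}{4\eta}\le\frac{3r^2}{2\eta}.
\]
Hence $\re(\zeta\cdot\zeta)\ge\frac\eta2\|\re\zeta\|^2$, and \eqref{eq:bil} gives the claim.
\end{proof}

So at each complex time the imaginary part of a trajectory is a contracting function of its real part. We extend this function to all of $E$, on the quarter circle parametrized by $I:=[0,\pi/2]$.

\begin{Lemma}[Feedback law]\label{le:feed}
Assume that $A$ is finite. There are $\kappa'<1$ and a continuous map $K:I\times E\to E$ such that $K(\phi,\cdot)$ is $\kappa'$-Lipschitz for every $\phi\in I$, and
\begin{equation}\label{eq:feed}
\im\gamma_a(e^{\ii\phi})=K\big(\phi,\re\gamma_a(e^{\ii\phi})\big)\qquad\text{for all }a\in A,\ \phi\in I .
\end{equation}
\end{Lemma}

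\begin{proof}
Write $\gamma_a(e^{\ii\phi})=u_a(\phi)+\ii v_a(\phi)$. As $A$ is finite, the functions $u_a,v_a$ have a common Lipschitz constant $L$. Choose $R>0$ so large that $\kappa':=(\kappa^2+4L^2/R^2)^{1/2}<1$. By Lemma \ref{le:cone} and the Cauchy--Schwarz inequality,
\begin{align*}
\|v_a(\phi)-v_{a'}(\phi')\|&\le\kappa\|u_a(\phi)-u_{a'}(\phi)\|+L|\phi-\phi'|\\
&\le\kappa\|u_a(\phi)-u_{a'}(\phi')\|+2L|\phi-\phi'|\\
&\le\kappa'\big(\|u_a(\phi)-u_{a'}(\phi')\|^2+R^2|\phi-\phi'|^2\big)^{1/2}.
\end{align*}
Thus $(R\phi,u_a(\phi))\mapsto v_a(\phi)$ is well defined and $\kappa'$-Lipschitz on a subset of $\R\oplus E$. Let $\tilde K$ be an extension given by Lemma \ref{le:K}, and set $K(\phi,u):=\tilde K(R\phi,u)$.
\end{proof}

\section{Dimension reduction of one group of points}\label{sec:one}

We now let every point of $\R^d$ obey the law \eqref{eq:feed}. With $\tau$ as in \eqref{eq:tau}, put
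\[
\Theta(\eta):=\frac{1+\tau^2}{1-\tau^2}=\frac{\log^2(1/\eta)+\pi^2}{\log^2(1/\eta)-\pi^2}.
\]
Since $\log\frac{1+s}{1-s}\le3s$ for $0\le s\le1/4$, we have
\begin{equation}\label{eq:logtheta}
\log\Theta(\eta)\le\frac{3\pi^2}{\log^2(1/\eta)}\qquad\text{for }\eta\le e^{-2\pi}.
\end{equation}

\begin{Theorem}\label{th:ext}
Under assumption \eqref{eq:near} there is a $\Theta(\eta)$-embedding $F:\R^d\to\R^d\oplus\R^k$ such that $F(a)=(0,f(a))$ for every $a\in A$.
\end{Theorem}

A map of distortion at most $1+\eta$ satisfies \eqref{eq:near} after rescaling, so this contains Theorem \ref{in:ext}.

\begin{proof}
In the first three steps $A$ is finite and $K$ is the map of Lemma \ref{le:feed}.

\textit{First step: a trajectory for every point.} Let $\mathcal H$ be the real Hilbert space of sequences $c=(c_n)_{n\ge1}$ with
\begin{equation}\label{eq:H}
c_n\in\R^d\oplus\{0\}\ \text{ for even }n,\qquad c_n\in\{0\}\oplus\R^k\ \text{ for odd }n,\qquad\|c\|_{\mathcal H}^2:=\frac\pi4\sum_{n\ge1}\|c_n\|^2<\infty .
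\end{equation}
By Lemma \ref{le:trig}, the operators
\begin{equation}\label{eq:CS}
(\mathcal Cc)(\phi):=\sum_{n\ge1}c_n\cos n\phi,\qquad(\mathcal Sc)(\phi):=\sum_{n\ge1}c_n\sin n\phi
\end{equation}
are linear isometries from $\mathcal H$ into $L^2(I;E)$, and $\mathcal S$ is onto. Fix $x\in\R^d$ and consider the equation
\begin{equation}\label{eq:RH}
(\mathcal Sc)(\phi)=K\big(\phi,(x,0)+(\mathcal Cc)(\phi)\big)\qquad\text{for almost every }\phi\in I .
\end{equation}
Its right-hand side lies in $L^2(I;E)$, because $K$ is continuous and of linear growth. Applying $\mathcal S^{-1}$ to it defines a map $T_x:\mathcal H\to\mathcal H$ with
\[
\|T_xc-T_xc'\|_{\mathcal H}\le\kappa'\|\mathcal Cc-\mathcal Cc'\|_{L^2}=\kappa'\|c-c'\|_{\mathcal H}.
\]
By Banach's fixed point theorem, \eqref{eq:RH} has exactly one solution $c(x)\in\mathcal H$. We define
\[
\Gamma_x(z):=(x,0)+\sum_{n\ge1}c_n(x)z^n\quad(|z|<1),\qquad F(x):=\Gamma_x(\tau)\in E .
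\]
The $L^2$ boundary function $\Gamma_x^*$ of $\Gamma_x$ has real part $(x,0)+\mathcal Cc(x)$ and imaginary part $\mathcal Sc(x)$ on the quarter circle. Hence \eqref{eq:RH} says that
\begin{equation}\label{eq:law}
\im\Gamma_x^*(e^{\ii\phi})=K\big(\phi,\re\Gamma_x^*(e^{\ii\phi})\big)\qquad\text{for almost every }\phi\in I .
\end{equation}

\textit{Second step: the selected points keep their trajectories.} Let $a\in A$. By \eqref{eq:traj}, the constant Taylor coefficient of $\gamma_a$ is $(a,0)$, and the others form an element of $\mathcal H$. By \eqref{eq:feed} this element solves \eqref{eq:RH} for $x=a$. Uniqueness gives $\Gamma_a=\gamma_a$, and so $F(a)=\gamma_a(\tau)=(0,f(a))$.

\textit{Third step: mutual distances.} Let $x,x'\in\R^d$ and $\Psi:=\Gamma_x-\Gamma_{x'}$. The Taylor coefficients of $\Psi$ are real and square summable. Its first $d$ components are even functions and its last $k$ components are odd. By \eqref{eq:law} and the Lipschitz bound on $K(\phi,\cdot)$,
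\[
\|\im\Psi^*(e^{\ii\phi})\|\le\|\re\Psi^*(e^{\ii\phi})\|\qquad\text{for almost every }\phi\in I .
\]
Lemma \ref{le:harnack} therefore gives
\[
\frac{1-\tau^2}{1+\tau^2}\|\Psi(0)\|^2\le\|\Psi(\tau)\|^2\le\frac{1+\tau^2}{1-\tau^2}\|\Psi(0)\|^2 .
\]
As $\Psi(0)=(x-x',0)$ and $\Psi(\tau)=F(x)-F(x')$, the map $F$ is a $\Theta(\eta)$-embedding.

\textit{Fourth step: infinite sets.} Choose nonempty finite sets $A_1\subset A_2\subset\dots$ whose union is dense in $A$, and let $F_m$ be the map constructed for $A_m$. These maps have a common Lipschitz constant and agree on $A_1$. By the Arzel\`a--Ascoli theorem a subsequence converges locally uniformly. The limit is a $\Theta(\eta)$-embedding. It equals $(0,f)$ on every $A_m$, hence on $A$ by continuity.
\end{proof}

Combining Theorem \ref{th:ext} with Lemma \ref{le:JL}, we can move a finite set into a subspace of logarithmic dimension while nearly preserving \emph{all} distances of the ambient space.

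\begin{Corollary}\label{co:amb}
Let $0<\eta<e^{-\pi}$, $N\ge2$, and $k:=\lceil12\eta^{-2}\log N\rceil$. Let $A\subset\R^d$ have at most $N$ points and contain $0$. Then there is a $\Theta(\eta)$-embedding $G:\R^d\to\R^d\oplus\R^k$ with $G(0)=0$ and $G(A)\subset\{0\}\oplus\R^k$.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{th:ext} to $f(a)=Ma$, with $M$ from Lemma \ref{le:JL}.
\end{proof}

\begin{Remark}
The corollary also covers points which react to earlier images, a dependence of the kind met in \cite[Section 5]{BFJS15}. Suppose that $r$ batches of fewer than $N$ points of $\R^d$ arrive, each chosen after the images of the previous ones have been announced. We maintain an embedding $\R^d\to\R^d\oplus\R^{ik}$, starting from the identity, whose $\R^d$-component vanishes on the first $i$ batches. For the next batch we apply Corollary \ref{co:amb} to this component, with a new matrix. Since $G(0)=0$, the announced images stay in place. By \eqref{eq:logtheta}, distortion $1+\eps$ is attained in total dimension $r\,e^{O(\sqrt{r/\eps})}\log N$ for $0<\eps\le1$.
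\end{Remark}

\section{Dimension reduction with priorities}\label{sec:prior}

Treating longer and longer initial segments of the ranking one after the other would accumulate a loss for each of them. We avoid this by working on disjoint blocks of coordinates in parallel, where the losses do not accumulate. One such round improves the overhead for all ranks at once.

\begin{Proposition}\label{pr:round}
Let $B\ge e^{2\pi}$ be real, and let $x_1,\dots,x_n\in\ell_2$ have overhead $B^8$. Then there is a $\Theta(1/B)$-embedding $G:\{x_1,\dots,x_n\}\to\ell_2$ such that $G(x_1),\dots,G(x_n)$ have overhead $B^7$.
\end{Proposition}

\begin{proof}
\textit{First step: the maps on the blocks.} Choose an integer $s$ with $B^s\ge B^8\lambda_n$. Split the coordinates of $\R^{B^s}$ into the blocks
\[
I_i:=\{l\in\N:\ B^{i-1}<l\le B^i\},\qquad i=0,\dots,s,
\]
and let $\Pi_i$ be the projection onto $\R^{I_i}$. For $i\le5$ let $G_i$ be the identity of $\R^{I_i}$. For $i\ge6$ put
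\[
J_i:=\{j\le n:\ \lambda_j\le B^{i-6}\},\qquad A_i:=\{0\}\cup\{\Pi_ix_j:\ j\in J_i\}.
\]
The set $A_i$ has at most $N_i:=2^{B^{i-6}}$ points. Corollary \ref{co:amb} with $\eta=1/B$ provides a $\Theta(1/B)$-embedding
\[
G_i:\R^{I_i}\to\R^{I_i}\oplus\R^{k_i},\qquad k_i=\lceil12B^{i-4}\log2\rceil\le B^{i-3},
\]
with $G_i(0)=0$ and $G_i(A_i)\subset\{0\}\oplus\R^{k_i}$. We call $\R^{I_i}$ the \emph{old part} and $\R^{k_i}$ the \emph{new part} of the target of $G_i$. For $i\le5$ there is only an old part. The map
\[
G(x):=\big(G_0(\Pi_0x),\dots,G_s(\Pi_sx)\big)
\]
is a $\Theta(1/B)$-embedding, being an orthogonal sum of such embeddings.

\textit{Second step: the order of the coordinates.} Give the old part of block $i$ the level $i$, and its new part the level $i-3$. List the coordinates of the target of $G$ by increasing level. There are at most two parts of level $p$, each of dimension at most $B^p$. Hence the parts of level at most $p$ occupy an initial segment of at most $2\sum_{i=0}^pB^i\le4B^p$ coordinates.

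\textit{Third step: the support of $G(x_j)$.} Suppose that $G(x_j)$ is nonzero in the old part of block $i$. Then $i\le5$ or $j\notin J_i$, and in both cases $B^i\le B^6\lambda_j$. Suppose next that it is nonzero in the new part of block $i$. Since $G_i(0)=0$, we must have $\Pi_ix_j\neq0$. The assumed overhead gives $B^{i-1}<B^8\lambda_j$, that is, $B^{i-3}<B^6\lambda_j$.

So every part in which $G(x_j)$ is nonzero has a level $p$ with $B^p\le B^6\lambda_j$. By the second step, $G(x_j)$ vanishes outside the first $4B^6\lambda_j\le B^7\lambda_j$ coordinates.
\end{proof}

\begin{Theorem}\label{th:main}
Let $0<\eps\le1$ and let $x_1,x_2,\dots$ be a finite or infinite sequence in a real Hilbert space. There is a $(1+\eps)$-embedding $F:\{x_1,x_2,\dots\}\to\ell_2$ such that $F(x_1),F(x_2),\dots$ has overhead $e^{98/\sqrt\eps}$.
\end{Theorem}

\begin{proof}
\textit{First step: finite sequences.} Define $B_m$ for $m\ge0$ by
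\[
\log B_m=\Big(\frac87\Big)^m\frac{14}{\sqrt\eps}.
\]
Then $B_m\ge e^{2\pi}$, and $B_m^7=B_{m-1}^8$ for $m\ge1$. A sequence of $n$ points can be placed isometrically in $\R^n$, where it has overhead $B_{m_0}^8$ for any $m_0$ with $B_{m_0}^8\ge n$. Apply Proposition \ref{pr:round} successively with $B=B_{m_0},B_{m_0-1},\dots,B_0$, each time to the points produced by the preceding round. The final overhead is $B_0^7=e^{98/\sqrt\eps}$. The composition of the rounds is a $\Theta$-embedding, where by \eqref{eq:logtheta}
\[
\log\Theta\le\sum_{m\ge0}\frac{3\pi^2}{\log^2B_m}=\frac{3\pi^2}{196}\cdot\frac{64}{15}\,\eps<0.65\,\eps<\eps\log2\le\log(1+\eps).
\]

\textit{Second step: infinite sequences.} Let $F_n$ be the embedding of the first $n$ points. Subtracting $F_n(x_1)$ does not change the overhead, so we may assume $F_n(x_1)=0$. For fixed $j$, the vectors $F_n(x_j)$ with $n\ge j$ then lie in a bounded subset of one finite-dimensional space. Along a diagonal subsequence they converge for every $j$, and the limit has both required properties.
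\end{proof}

This proves Theorem \ref{in:main}(a).

\begin{Remark}
The sets $A_i$ of a round depend on all the matrices of the earlier rounds, but on none of the current round. This is why Lemma \ref{le:JL} applies to them directly, and it is the place where the renewal of matrices, as in \cite{BFJS15}, is needed.
\end{Remark}

\begin{Remark}
For $n$ points and $\eps\le1/2$ one can also keep the classical total dimension. Put $k:=\lceil12\eps^{-2}\log(n+1)\rceil$, leave the first $k$ coordinates of $F$ unchanged, and map the remaining ones to $\R^k$ by Lemma \ref{le:JL}. The result lies in $\R^{2k}$ and has distortion $1+O(\eps)$, and the overhead is at most doubled.
\end{Remark}

\section{How large the dimension has to be}\label{sec:lower}

The factor $e^{O(1/\sqrt\eps)}$ cannot be avoided, even with a single group of preferred points. The example is the Boolean cube, with the unit vectors $e_1,\dots,e_j$ ranked first. The idea is that a near-isometry is almost additive, so that along with the unit vectors it must pull most sums of $e^{c/\sqrt\eps}$ of them close to a subspace of the same dimension.

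\begin{Theorem}\label{th:lower}
Let $0<\eps\le1$ and $j\ge2^{10}e^{1/(9\sqrt\eps)}$. If $F:\{0,1\}^j\to\ell_2$ has distortion at most $1+\eps$ with respect to the Euclidean metric, then
\[
k:=\dim\operatorname{span}\{F(e_1),\dots,F(e_j)\}\ \ge\ \frac1{16}\,e^{1/(20\sqrt\eps)}\log j .
\]
\end{Theorem}

\begin{proof}
Put $\delta:=3\eps$. After rescaling we have
\[
\|x-x'\|^2\le\|F(x)-F(x')\|^2\le(1+\delta)\|x-x'\|^2 .
\]
Write $F=P+Q$, where $P(x)$ is the orthogonal projection of $F(x)$ onto the span in the statement. Then $Q(e_1)=\dots=Q(e_j)=0$. Let
\[
l:=\Big\lfloor\frac1{8\sqrt\delta}\Big\rfloor,\qquad m:=2^l,\qquad q:=\lfloor j/m\rfloor .
\]
Since $\frac1{20}<\frac{\log2}{8\sqrt3}<\frac1{18}$, we have $\frac12e^{1/(20\sqrt\eps)}\le m\le e^{1/(18\sqrt\eps)}$. The assumption on $j$ gives $\sqrt j\ge32m$, and therefore $q\ge j/(2m)\ge16\sqrt j$.

\textit{First step: approximate additivity.} For any four vectors,
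\[
\|p_1-p_2+p_3-p_4\|^2=\|p_1-p_2\|^2+\|p_2-p_3\|^2+\|p_3-p_4\|^2+\|p_4-p_1\|^2-\|p_1-p_3\|^2-\|p_2-p_4\|^2 .
\]
Let $x,x'\in\{0,1\}^j$ have disjoint supports of size $\mu$ each. Apply the identity to the images of $0,x,x+x',x'$. Its right-hand side is at most $4(1+\delta)\mu-4\mu$. Projecting, we obtain
\begin{equation}\label{eq:add}
\|Q(x+x')-Q(x)-Q(x')+Q(0)\|\le2\sqrt{\delta\mu}.
\end{equation}

\textit{Second step: $Q$ is concentrated on random sums.} Fix $m$ disjoint groups of $q$ indices in $\{1,\dots,j\}$. Choose $s_r$ uniformly in the $r$-th group, independently for $r=1,\dots,m$, and put $\xi_J:=\sum_{r\in J}e_{s_r}$. For a random vector $Z$ let $\sigma(Z):=(\E\|Z-\E Z\|^2)^{1/2}$. This is a seminorm which vanishes on constants and is at most $\sup\|Z\|$, and its square is additive on independent vectors. We claim that
\[
\sigma(Q(\xi_J))\le i\sqrt{2\delta\cdot2^i}\qquad\text{whenever }|J|=2^i\le m .
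\]
For $i=0$ we have $Q(\xi_J)=0$. For $i\ge1$ split $J$ into halves $J',J''$. By \eqref{eq:add}, independence, and induction,
\[
\sigma(Q(\xi_J))\le\big(\sigma(Q(\xi_{J'}))^2+\sigma(Q(\xi_{J''}))^2\big)^{1/2}+2\sqrt{\delta\cdot2^{i-1}}\le(i-1)\sqrt{2\delta\cdot2^i}+\sqrt{2\delta\cdot2^i}.
\]
In particular $\xi:=\xi_{\{1,\dots,m\}}$ satisfies $\sigma(Q(\xi))^2\le2\delta l^2m\le m/32$. By Markov's inequality, at least half of the $q^m$ values $x$ of $\xi$ satisfy
\begin{equation}\label{eq:good}
\|Q(x)-\E Q(\xi)\|\le\sqrt m/4 .
\end{equation}

\textit{Third step: packing.} At most $2^mq^{m/2}$ values of $\xi$ differ from a given one in at most $m/2$ groups. Choosing greedily, we find a set $\mathcal Z$ of values satisfying \eqref{eq:good}, any two of which differ in more than $m/2$ groups, with
\[
|\mathcal Z|\ge\frac{q^{m/2}}{2^{m+1}}\ge\Big(\frac q{16}\Big)^{m/2}\ge j^{m/4}.
\]
For distinct $x,x'\in\mathcal Z$ we have $\|F(x)-F(x')\|^2\ge m$ and $\|Q(x)-Q(x')\|^2\le m/4$. Hence $\|P(x)-P(x')\|\ge\frac{\sqrt3}2\sqrt m$. On the other hand, all $P(x)$ with $x\in\mathcal Z$ lie within $2\sqrt m$ of $P(0)$, in a space of dimension $k$. Comparing volumes gives $|\mathcal Z|\le(1+8/\sqrt3)^k\le e^{2k}$. Thus $k\ge\frac m8\log j$, and the lower bound on $m$ concludes the proof.
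\end{proof}

This proves Theorem \ref{in:main}(b).

\begin{Remark}
The order $1/\log^2(1/\eta)$ in Theorem \ref{th:ext} is optimal, as the one-dimensional example of \cite{MMMR18} shows. Theorem \ref{th:lower} shows that it cannot be improved for Johnson--Lindenstrauss matrices either. Indeed, let $M$ be given by Lemma \ref{le:JL} for $\{e_1,\dots,e_j\}$, with $k=\lceil12\eta^{-2}\log j\rceil$. Suppose that, for all large $j$, the map $e_i\mapsto Me_i$ has an outer extension to $\R^j$ of distortion $1+\eps\le2$. Letting $j\to\infty$ we get $192\,\eta^{-2}\ge e^{1/(20\sqrt\eps)}$, that is, $\eps\ge(20\log(192\,\eta^{-2}))^{-2}$.
\end{Remark}

\begin{Remark}
We have not tried to bring the constants $98$ and $1/20$ together, and we make no claim about the time needed to compute the embedding.
\end{Remark}

\section{Appendix}

We prove the two facts used in Theorem \ref{th:ext}. Recall that $I=[0,\pi/2]$.

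\begin{Lemma}\label{le:trig}
The operators $\mathcal C$ and $\mathcal S$ of \eqref{eq:CS} are linear isometries from the space $\mathcal H$ of \eqref{eq:H} into $L^2(I;E)$, and $\mathcal S$ is onto.
\end{Lemma}

\begin{proof}
In $L^2(0,\pi)$ the functions $\sin n\phi$, $n\ge1$, form an orthogonal basis and the functions $\cos n\phi$, $n\ge1$, form an orthogonal system. All have squared norm $\pi/2$. The reflection $\phi\mapsto\pi-\phi$ multiplies $\sin n\phi$ by $(-1)^{n+1}$ and $\cos n\phi$ by $(-1)^n$. Therefore the sines, and likewise the cosines, with $n$ of a fixed parity are orthogonal in $L^2(I)$ and have squared norm $\pi/4$. Terms of different parity take values in orthogonal subspaces of $E$. This proves that both operators are isometries.

Extending a function in $L^2(I)$ symmetrically, respectively antisymmetrically, about $\pi/2$ shows that the sines with odd $n$, respectively even $n$, are complete in $L^2(I)$. Hence $\mathcal S$ is onto.
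\end{proof}

\begin{Lemma}[Harnack's inequality with symmetry]\label{le:harnack}
Let $\Psi(z)=\sum_{n\ge0}\psi_nz^n$ with $\psi_n\in E$ and $\sum_n\|\psi_n\|^2<\infty$, and let $\Psi^*$ be its $L^2$ boundary function. Assume that each component of $\Psi$ is even or odd, and that $\|\im\Psi^*(e^{\ii\phi})\|\le\|\re\Psi^*(e^{\ii\phi})\|$ for almost every $\phi\in I$. Then, for $0\le\tau<1$,
\[
\frac{1-\tau^2}{1+\tau^2}\|\Psi(0)\|^2\le\|\Psi(\tau)\|^2\le\frac{1+\tau^2}{1-\tau^2}\|\Psi(0)\|^2 .
\]
\end{Lemma}

\begin{proof}
The function $h:=\Psi\cdot\Psi$ is holomorphic in the unit disc, is even, and has real Taylor coefficients. For real $t$ it satisfies $h(t)=\|\Psi(t)\|^2$. As $r\uparrow1$, the functions $\Psi(re^{\ii\phi})$ converge to $\Psi^*$ in $L^2$ of the circle. So $h(re^{\ii\phi})$ converges to $h^*:=\Psi^*\cdot\Psi^*$ in $L^1$, and Poisson's formula holds:
\[
h(t)=\frac1{2\pi}\int_0^{2\pi}P_t(\phi)\,\re h^*(e^{\ii\phi})\,d\phi,\qquad P_t(\phi):=\sum_{n\in\mathbb Z}t^{|n|}e^{\ii n\phi},\qquad-1<t<1 .
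\]
By \eqref{eq:bil} and the assumption, $\re h^*\ge0$ almost everywhere on the quarter circle. The symmetries $h^*(-z)=h^*(z)$ and $h^*(\bar z)=\overline{h^*(z)}$ extend this to the whole circle. Since $h(\tau)=h(-\tau)$, we may compute $h(\tau)$ with the kernel
\[
\tfrac12\big(P_\tau(\phi)+P_{-\tau}(\phi)\big)=P_{\tau^2}(2\phi)=\frac{1-\tau^4}{1-2\tau^2\cos2\phi+\tau^4}.
\]
This kernel lies between $\frac{1-\tau^2}{1+\tau^2}$ and $\frac{1+\tau^2}{1-\tau^2}$, whereas $h(0)$ is computed with $P_0=1$. The claim follows.
\end{proof}

\end{document}
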